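\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}

\title[Carleson's problem on compact manifolds]{The sharp exponent for Carleson's problem on compact manifolds}
\author{Claude}
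\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to the endpoint, the regularity required in Carleson's problem on a general compact Riemannian manifold of dimension $n\ge4$. The solution to the Schr\"odinger equation converges almost everywhere to its initial datum, for all data in $H^s$, if $s>1-\frac1{2(n-1)}$. There is a smooth metric on the torus for which this fails whenever $s<1-\frac1{2(n-1)}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a smooth compact Riemannian manifold of dimension $n$, without boundary, and let $u=e^{it\Delta}u_0$ solve $i\partial_tu+\Delta u=0$. Carleson's problem asks for which $s$ we have
\begin{equation}\label{conv}
\lim_{t\to0}u(x,t)=u_0(x)\quad\text{for almost every }x\in M,\ \text{whenever }u_0\in H^s(M).
\end{equation}
In Euclidean space the answer is known. On the line the exponent is $1/4$ \cite{Car,DK}. In higher dimensions, Luc\`a and Rogers \cite{LR} proved that $s\ge\frac n{2(n+2)}$ is necessary, and Bourgain \cite{Bou} raised this to $\frac n{2(n+1)}$. Convergence above that exponent is due to Du, Guth and Li \cite{DGL} and Du and Zhang \cite{DZ}, and the endpoint was recently announced in \cite{OAI}. On the standard torus with $n\ge2$ the exponent is $\frac n{n+2}$; see \cite{CLS} for sufficiency and \cite{FT,CGZ} for necessity. For general $M$, the condition $s>1$ suffices by Sobolev embedding in time \cite{Cow}. Wang and Zhang \cite{WZ} lowered this to $s>3/4$ when $n=2$ and $s>9/10$ when $n=3$. For $n\ge4$, the literature known to us places the exponent between $\frac n{n+2}$ and $1$.

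Here we find its value.

\begin{corollary}\label{main}
Let $n\ge4$ and $s_n=1-\frac1{2(n-1)}$. If $s>s_n$, then \eqref{conv} holds on every $M$. There is a smooth metric on $\T^n$ for which \eqref{conv} fails for every $s<s_n$.
\end{corollary}

A maximal estimate provides a version of $u$ that is continuous in $t$ for almost every $x$, so this follows from the next two theorems.

\begin{theorem}\label{upper}
Let $n\ge4$ and $s>s_n$. Then, for all smooth $f$,
\[
\Big\|\sup_{0<t<1}|e^{it\Delta}f|\Big\|_{L^2(M)}\le C_{s,M}\|f\|_{H^s(M)}.
\]
\end{theorem}

\begin{theorem}\label{lower}
Let $n\ge3$. There are a smooth metric on $\T^n$, a function $f\in\bigcap_{s<s_n}H^s$ and a sequence $t_j\to0$ such that $\limsup_j|e^{it_j\Delta}f|=\infty$ on a set of positive measure.
\end{theorem}

We do not decide the endpoint. Nor do we settle the case $n=3$, where our arguments place the exponent between $3/4$ and $19/24$.

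At frequency $N$, the flow is given by an oscillatory integral on time intervals of length $1/N$. There are $N$ such intervals, and so a typical one accounts for the supremum on only a proportion $1/N$ of the manifold. We therefore need a sharp form of the Du--Zhang estimate for small sets and variable coefficients. This is Proposition~\ref{local}, whose exponents match the Euclidean examples of Du, Kim, Wang and Zhang \cite{DKWZ}. We apply refined decoupling \cite{GIOW}, in the weighted form of Carbery, Iliopoulou and Wang \cite{CIW}, at each scale and in the lowest dimension available, following Bourgain and Guth \cite{BG}. Whenever that dimension rises, the set must spread in a new direction. An entropy argument, which takes the place of the multilinear Kakeya inequality \cite{BCT}, adds up these gains even when they occur at different scales.

The counterexample is a product of two waves. One is the drifting interference pattern of \cite{LR,Bou}, on a flat $\T^{n-3}$. The other is a packet of diameter about $N^{-1/2}$ that sweeps through $\T^3$ for almost unit time. Such a packet would normally spread along its path, as its higher frequencies travel faster. We place very weak lenses in the metric that send those frequencies a longer way round, as in optical pulse compression \cite{Tre}, and that move the packet to a new track after each lap. The construction borrows the perturbation of jets of geodesic flows from Klingenberg and Takens \cite{KT}, the storage of digits by a baker's map from Moore \cite{Mo}, and the comb states of Gottesman, Kitaev and Preskill \cite{GKP}.

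\section{The decoupling lemma}

In this section and the next two we prove the following estimate.\footnote{The notation $A\lesssim B$ means $A\le CB$, with $C$ independent of the large parameter $R$ or $N$, and $A\simeq B$ means $A\lesssim B\lesssim A$. Constants in exponents, as in $R^{O(\e)}$ or $K^{O(1)}$, depend only on $n$. A quantity is negligible if it decays faster than any power of the large parameter.}

\begin{proposition}\label{local}
Let $k\in\{n-1,n\}$ with $k\ge3$, and put
\[
\gamma=\frac k{k+1},\qquad\theta=\frac2{k(k+1)},\qquad\gamma_0=\gamma-\theta\,\frac{n+k}2 .
\]
Let $1/\e$ be a large integer. For $z=(x,t)\in\R^{n+1}$ with $|z|\lesssim R$, and $|\xi|\lesssim1$, let
\[
\phi(z,\xi)=x\cdot\xi-t|\xi|^2+\phi_1(z,\xi),\qquad|\nabla_z\partial_\xi^\alpha\phi_1|\le C_\alpha R^{-\e},
\]
be real. Suppose that $X\subset B(0,R)$ has $O(r^n)$ points in each ball of radius $r\ge1$. Then, for any unit cube $\tau_0$ at bounded distance from the origin,
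\[
\sum_{p\in X}\Big|\int_{\tau_0}e^{i\phi(p,\xi)}f(\xi)\,d\xi\Big|^2\lesssim R^{\gamma_0+O(\e)}(\#X)^\theta\|f\|_2^2 .
\]
\end{proposition}

Put $J=\e^{-2}$, $\delta=\e^4$ and $K=R^{1/(2J)}$. We may suppose that $K$ is a large integer. Write $\pi_\xi z=\nabla_\xi\phi(z,\xi)$. The map $z\mapsto(\pi_\xi z,t)$ is bi-Lipschitz, and
\begin{equation}\label{proj}
\pi_{\xi'}z-\pi_{\xi'}z'=\pi_\xi z-\pi_\xi z'-2(t-t')(\xi'-\xi)+O\big(R^{-\e}|z-z'||\xi-\xi'|\big).
\end{equation}

For $1\le j\le J$, a \emph{packet} of level $j$ is a triple $\Pi=(Q,\tau,v)$. Here $Q\subset\R^{n+1}$ is a grid cube of side $K^{2j}$ that meets $X$, $\tau\subset\tau_0$ is a grid cube of side $K^{-j}$, and $v\in K^j\Z^n$ satisfies $|v|\le CK^{2j}$. Denote the centres by $z_Q$ and $\xi_\tau$. The packets of level $0$ are $(\{p\},\tau_0,0)$ with $p\in X$. Set
\[
c_\Pi=K^{jn/2}\int_\tau e^{i\phi(z_Q,\xi)+iv\cdot\xi}f(\xi)\,d\xi .
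\]
We must bound $\sum|c_\Pi|^2$ at level $0$. At level $J$ this sum is $O(\|f\|_2^2)$.

Let $\chi\in C_c^\infty((-1,1)^n)$ equal one on $[-\frac12,\frac12]^n$. Expanding in Fourier series around each subcube $\tau'\subset\tau$, we find $c_\Pi=\sum A_j(\Pi,\Pi')c_{\Pi'}$, up to a negligible error. The sum is over the packets $\Pi'=(Q',\tau',v')$ of level $j+1$ with $Q'\supset Q$ and $\tau'\subset\tau$, and
\[
A_j(\Pi,\Pi')=\frac{K^{-n/2}}{(2\pi)^n}\int\chi(\eta)\,e^{i[\phi(z_Q,\xi)-\phi(z_{Q'},\xi)+(v-v')\cdot\xi]}\,d\eta,\qquad\xi=\xi_{\tau'}+K^{-j-1}\eta .
\]
We give $\Pi$ and $\Pi'$ the coordinates
\[
\bx=\frac{v+\pi_{\xi_\tau}z_Q-\pi_{\xi_\tau}z_{Q'}}{K^j},\quad\bt=\frac{t_Q-t_{Q'}}{K^{2j}},\qquad\bv=\frac{v'}{K^j},\quad\zeta'=K^j(\xi_{\tau'}-\xi_\tau).
\]
Given $Q'$ and $\tau$, each unit cube contains $(\bx,\bt)$ for $O(1)$ packets $\Pi$. Apart from terms that depend on $\Pi$ or $\Pi'$ alone, the phase is
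\begin{equation}\label{model}
(\bx-\bv)\cdot\zeta-\bt|\zeta|^2+O(K^2R^{-\e}),\qquad\zeta=\zeta'+\eta/K,
\end{equation}
with the same bound for derivatives of the error. Thus the entry is negligible unless $(\bx,\bt)$ lies in the \emph{tube} of $\Pi'$, defined by $|\bt|\le K^2$ and $|\bx-2\bt\zeta'-\bv|\le KR^\delta$. We replace the other entries by zero. It remains to bound the norm of $A_0\cdots A_{J-1}$.

A \emph{cell} consists of the packets $\Pi'$ with given $Q'$ and $\tau$, and with $\bv$ in a given grid cube of side $K^2$. It has $K^{O(1)}$ members. Splitting each level into $O(1)$ classes, we may suppose that each $\Pi$ interacts with only one cell. We discard those that interact with none.

A \emph{configuration} $\cN$ consists of a set $\cN_j$ of packets of each level, integers $1\le k_j\le n+1$ for $j<J$, and, for each cell of level $j+1$, a plane $\zeta_0+V$ of dimension $k_j-1$. We require that $\zeta'$ be within $1/K$ of this plane for each packet of $\cN_{j+1}$ in the cell. With $P_j$ the restriction to $\cN_j$, we write
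\[
\|\cN\|=\|P_0A_0P_1\cdots A_{J-1}P_J\|_{\ell^2\to\ell^2}.
\]
For each cell, tile the $(\bx-2\bt\zeta_0,\bt)$--space by boxes of side $1$ in time and along $V$, and of side $K$ along $V^\perp$. A \emph{fibre} is a box containing a packet of $\cN_j$ that interacts with the cell. We call it adjacent to these packets, and to the packets of $\cN_{j+1}$ in the cell whose tubes meet it. Its \emph{time} is its projection to the $\bt$--axis. Let $\cF_j$ be the set of fibres, and let
\begin{itemize}
\item $D_j^\perp$ be the largest number of packets of $\cN_j$ in a fibre;
\item $D_j$ be the largest number of fibres adjacent to a packet of $\cN_{j+1}$;
\item $D_j^t$ be the largest number of times among the fibres adjacent to such a packet.
\end{itemize}

\begin{lemma}\label{dec}
For every configuration,
\[
\|\cN\|^2\lesssim R^{O(\e)}\prod_{j<J}K^{k_j-n-1}D_j^\perp\min\big\{D_j^{2/(k_j+1)},D_j^t\big\}.
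\]
\end{lemma}

\begin{proof}
We bound $P_jA_jP_{j+1}$ one cell at a time. The error in \eqref{model} contributes $K^{O(1)}R^{-\e}$, which is acceptable. After a Galilean transformation, $\zeta_0=0$. Write $\bx=(\bx',\bx'')\in V\times V^\perp$ and fix the cube of side $K$ that contains $\bx''$; each $\Pi'$ matters for only $R^{O(\delta)}$ of these. The $V^\perp$ component of $\zeta$ is $O(1/K)$. Integrating in it last and using Minkowski's inequality, it is enough to bound
\[
D_j^\perp\sum_{F\in\cF_j}\sup_F|U|^2,
\]
where $U(\bx',\bt)=\sum U_{\Pi'}$ is a sum of Schr\"odinger wave packets in $k_j-1$ space variables. These have width $K$, length $K^2$ and amplitude $O(K^{-n/2}|c_{\Pi'}|)$.

Orthogonality at each fixed time bounds the sum over $F$ by $K^{k_j-n-1}D_j^t\sum|c_{\Pi'}|^2$, up to $R^{O(\delta)}$. This suffices if $k_j=1$. Otherwise let $q=\frac{2(k_j+1)}{k_j-1}$. Refined decoupling \cite[Theorem 4.2]{GIOW} states that, if $Y$ is a union of $K$--cubes that each meet at most $\mu$ of the wave packets, then
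\[
\|U\|_{L^q(Y)}\lesssim K^{\e}\mu^{\frac12-\frac1q}\Big(\sum\|U_{\Pi'}\|_q^q\Big)^{1/q}.
\]
By pigeonholing we may suppose that there are $W$ packets, with $|c_{\Pi'}|\simeq1$, and that each cube of $Y$ meets $\simeq\mu$ of them. Then $Y$ meets $O(WD_j/\mu)$ fibres. As $1-\frac2q=\frac2{k_j+1}$, the inequalities of Bernstein and H\"older bound the sum over $F$ by
\[
K^{O(\e)}(WD_j)^{1-\frac2q}K^{-n}\big(WK^{k_j+1}\big)^{\frac2q}=K^{O(\e)}K^{k_j-n-1}D_j^{2/(k_j+1)}W .\qedhere
\]
\end{proof}

From now on $\cN$ is a configuration of nonzero norm that maximises
\begin{equation}\label{max}
\|\cN\|\Big(\prod_j\#\cN_j\ \prod_{j<J}\#\cF_j\,D_j^\perp D_jD_j^t\,R^{k_j}\Big)^{-\delta}.
\end{equation}
We may compare it with the configuration that has all the packets and $k_j=n+1$. Since $J\delta=\e^2$, it suffices to bound $\|\cN\|$.

Consider the \emph{layers} $\cN_0,\cF_0,\cN_1,\dots,\cF_{J-1},\cN_J$. Given consecutive layers $\cA,\cA'$, we label the elements of $\cA$: packets by themselves, and fibres either by themselves or by their times. The largest number $D$ of labels adjacent to an element of $\cA'$ is then $D_j^\perp$, $D_j$ or $D_j^t$, respectively.

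\begin{lemma}\label{good}
At least half of each layer can be declared good in such a way that:
\begin{enumerate}
\item[(i)] For each pair $\cA,\cA'$ and each labelling, there are weights $\rho(\alpha,\alpha')\ge0$, supported on adjacent good pairs, such that for good $\alpha\in\cA$ and $\alpha'\in\cA'$,
\[
\sum_{\alpha'}\rho(\alpha,\alpha')=\frac1{\#\cA},\quad\sum_\alpha\rho(\alpha,\alpha')\lesssim\frac1{\#\cA'},\quad\sum_{\alpha\text{ with a given label}}\rho(\alpha,\alpha')\lesssim\frac1{D\,\#\cA'} .
\]
\item[(ii)] If $k_j\ge2$ and a cell of level $j+1$ has good packets, then their frequencies $\zeta'$ are not all within $20\sqrt n/K$ of a plane of dimension $k_j-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Removing packets does not increase any factor of the product in \eqref{max}. Hence, if it multiplies one factor by at most $\eta$, it multiplies $\|\cN\|$ by at most $\eta^\delta$.

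We work downwards from $\cN_J$. Suppose that all but a proportion $\eta$ of $\cA'$ is good. Take a maximal $\rho$, supported on adjacent pairs with $\alpha'$ good, for which the three sums are at most $1/\#\cA$, $1/(\eta\#\cA')$ and $1/(\eta^2D\#\cA')$. The second bound is attained by a proportion at most $\eta$ of $\cA'$, and for each $\alpha'$ the third is attained by at most $\eta D$ labels. Let $S\subset\cA$ be the set where the first bound is not attained. By maximality, if $\alpha\in S$ is adjacent to $\alpha'$, then $\alpha'$ is not good, or one of the other two bounds is attained. Splitting the configuration accordingly, the triangle inequality gives
\[
1\le(1-\#S/\#\cA)^\delta+(2\eta)^\delta+\eta^\delta .
\]
Thus $\#S/\#\cA\to0$ as $\eta\to0$. We discard $S$ for each labelling.

Whenever we reach a layer $\cN_{j+1}$, we also discard the cells whose remaining packets violate (ii). These packets split into $O(1)$ configurations with $k_j$ lowered by one. For each of them the product in \eqref{max} is multiplied by at most $K^{O(1)}/R$, so their norms are $o(\|\cN\|)$. The same argument then shows that they form a proportion $o(1)$ of $\cN_{j+1}$. As the number of layers is independent of $R$, the lemma follows by taking the successive values of $\eta$ small enough.
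\end{proof}

\section{The entropy lemma}

We record the configuration in step functions on $[0,1]$, defined on $[\frac jJ,\frac{j+1}J)$ by
\[
K^{2g}=\min\{D_j^{2/(k_j+1)},D_j^t\},\qquad K^{-2\omega}=K^{k_j-n-1}D_j^\perp,\qquad K^{n+2-2d'}=D_jD_j^\perp .
\]
Put $G(b)=\int_b^1g$ and $d(b)=\int_0^bd'$. Up to errors $O(\e)$ we have $0\le\omega\le d'$ and
\begin{equation}\label{rates}
0\le g\le1-\frac2{k_j+1}(d'-\omega),\qquad\log_R\|\cN\|^2\le\int_0^1(g-\omega),
\end{equation}
the last by Lemma~\ref{dec}. For $2\le i\le n+1$, let $\bar b_i$ be the least $j/J$ with $k_j\ge i$, or $1$ if there is none. In the following lemma, $m_i$ measures the spreading of $X$ in the $i$th direction.

\begin{lemma}\label{ent}
We have $d(b)\ge b/2-O(\e)$ for all $b$. Let $\beta\in J^{-1}\Z\cap[\bar b_{k+1},1]$ and $E=d(\beta)-\beta/2$. Then there are $0\le b_i\le\bar b_i$ such that
\[
\log_R\#X\ge\frac{n+1}2\beta-E+G(\beta)-\int_\beta^1\omega+\sum_{i=2}^{n+1}m_i-O(\e),
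\]
where
\[
m_i=\begin{cases}\frac12(\beta-b_i)-E+G(\beta)&\text{if }i\le k,\\[2pt]
G\big(\frac12(\beta+b_i)\big)&\text{if }i>k\text{ and }b_i\le\beta,\\[2pt]
\frac12(b_i-\beta)+G(b_i)&\text{if }i>k\text{ and }b_i>\beta.\end{cases}
\]
\end{lemma}

\begin{proof}
A \emph{path} is a sequence of adjacent good elements, one from each layer. It starts at a point $p=(x,t)\in X$, and we write $\xi$ for the centre of its last frequency cube. By \eqref{proj} and induction, its packets satisfy
\begin{equation}\label{near}
p\in Q_j,\qquad\xi\in\tau_j,\qquad|\pi_\xi p-\pi_\xi z_{Q_j}-v_j|\lesssim K^jR^\delta .
\end{equation}
Thus $(p,\xi)$ determines the path up to $R^{O(\e^2)}$ choices. Let $[\,\cdot\,]_a$ denote the grid cube of side $R^a$ containing a point, and put
\[
\cB(a,b)=\big(\xi,[\pi_\xi p]_a,[t]_b\big).
\]
The part $\Pi_{\ge b}$ of the path at levels $j\ge Jb$ determines $\cB(b/2,b)$ up to $K^{O(1)}$ choices. Entropy $H$ and mutual information $I$ are taken to base $R$, so such an ambiguity costs $O(\e^2)$. The variable $a$ will run over $\beta/2+\e\Z$ with $\beta/2\le a<1$, so these costs total $O(\e)$. We omit errors $O(\e)$ from now on.

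\emph{Step 1: random paths.} Choose a good $p$ uniformly, and move up from $\alpha$ to $\alpha'$ with probability $\#\cA\,\rho(\alpha,\alpha')$. Label the fibres by themselves when $j<J\beta$, and by time otherwise. This is the main path.

Next we construct its companions. Start with $V_1=\{0\}$ and run through $j=0,\dots,J-1$. Let $V_{i-1}$ be the current space. At level $j+1$ the main path has frequency $\zeta'$, in a cell with plane $\zeta_0+V$. Suppose that $V$ contains a unit vector at distance at least $1/2$ from $V_{i-1}$. By Lemma~\ref{good}(ii), the cell then has a good packet whose frequency is at least $4\sqrt n/K$ away from $\zeta'+V_{i-1}$. The $i$th companion follows the main path to this cell, switches to that packet, and continues independently. It uses the labels of the main path if $i\le k$, and labels by time if $i>k$. Let $\xi^i$ be its final frequency, let $e_i$ be a point of $R^{-\e}\Z^n$ nearest to $K^j(\xi^i-\xi)$, and set $b_i=j/J$ and $V_i=V_{i-1}+\R e_i$. Then
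\begin{equation}\label{comp}
\xi^i-\xi=R^{-b_i/2}\big(e_i+O(R^{-\e})\big),\qquad\dist(e_i,V_{i-1})\ge1/K .
\end{equation}
We repeat this until
\begin{equation}\label{close}
\text{every unit vector of $V$ is within $1/2$ of the current space,}
\end{equation}
and only then increase $j$. The current space then has dimension at least $k_j-1$, so $b_i\le\bar b_i$. Let $V_l$ be the last space, and put $b_i=1$ for $i>l$. Companions also satisfy \eqref{near}, with an extra factor $K$ at the switch, and we write $\cB^i$ for their version of $\cB$.

We condition on the most likely value of $(b_i,e_i)_i$, an event of probability $R^{-O(\e)}$. These are then constants. Let $i(a)$ be the largest $i\le l$ with $b_i/2+\e\le a$, or $1$ if there is none.

\emph{Step 2: entropy along a path.} Define a measure $\mathbb Q$ on paths by choosing a packet of $\cN_J$ uniformly and moving down from $\alpha'$ to $\alpha$ with weight $c\,\#\cA'\rho(\alpha,\alpha')$. By Lemma~\ref{good}(i), for small $c$ these weights have sum at most one, and each label has weight $O(1/D)$. The conditioned law of the main path is at most $R^{O(\e)}\mathbb Q$. The same holds for each companion, if $\mathbb Q$ includes a uniform choice within the cell at the switch.

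We use this as follows. Take disjoint intervals $[b,b')$. For each, let $Y$ be a function of $\Pi_{\ge b}$ such that, moving down from any $\Pi_{\ge b'}$, each value of $Y$ has weight at most $R^{-h}$. Then
\begin{equation}\label{KL}
\sum H(Y\,|\,\Pi_{\ge b'})\ge\sum h-O(\e).
\end{equation}
Indeed, the relative entropy with respect to $\mathbb Q$ is $O(\e)$. By the chain rule it is a sum of nonnegative terms, one for each layer, and those from $[b,b')$ add up to at least $h-H(Y\,|\,\Pi_{\ge b'})$.

First take $[0,\beta)$ and $Y=p$. Each level contributes $O(1/(D_jD_j^\perp))$ to the weight of a path, so
\begin{equation}\label{count}
H\big(p\,|\,\cB(\beta/2,\beta)\big)\ge\frac{n+2}2\beta-d(\beta)=\frac{n+1}2\beta-E .
\end{equation}
The same holds for $\cB^i$ when $i\le k$. By the hypothesis on $X$,
\begin{equation}\label{atom}
\text{a value of $\cB(a,b)$ with $a\le b$ allows only $O(R^{na+b-a})$ points $p$.}
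\end{equation}
Hence $E\ge0$. This argument applies with any multiple of $1/J$ in place of $\beta$, which proves the first assertion.

Next take the intervals $[2a,2a+2\e)\subset[\beta,1]$, omitting the $O(1)$ that are within $2\e$ of some $b_i$. Let $Y=([t]_{2a},[\pi_\xi p\bmod V_i]_a)$ with $i=i(a)$; up to the usual ambiguity this is a function of $\Pi_{\ge2a}$. In this range we may restrict $\mathbb Q$ to cells for which \eqref{close} holds with $V_i$. By \eqref{proj} and \eqref{near}, $Y$ and the packets above level $j$ determine $\bt$ up to $O(1)$, and $\bx\bmod V_i$ up to $O(R^\delta)$. By \eqref{close}, the projection $V^\perp\to V_i^\perp$ has a bounded right inverse, so at most $R^{O(\delta)}K^{i-k_j}$ packets of a fibre are allowed. The weight at this level is therefore at most
\[
R^{O(\delta)}\frac{K^{i-k_j}}{D_j^tD_j^\perp}\le R^{O(\delta)}K^{-2g+2\omega-(n+1-i)},
\]
and \eqref{KL} gives
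\begin{multline}\label{normal}
\sum_aH\big([t]_{2a},[\pi_\xi p\bmod V_{i(a)}]_a\,\big|\,\cB(a+\e,2a+2\e)\big)\\
\ge G(\beta)-\int_\beta^1\omega+\sum_{i=2}^{n+1}\frac{(b_i-\beta)_+}2 .
\end{multline}

Finally, for $2\le i\le l$ and with $b=a+b_i/2$, we claim that
\begin{equation}\label{time}
T_i:=\sum_{a\,:\,i(a)\ge i}H\big([t]_b\,\big|\,\cB^i(a,b+\e)\big)\ge m_i-\frac{(b_i-\beta)_+}2 .
\end{equation}
Here $a\ge(b+\e)/2$, so the companion's $\Pi_{\ge b+\e}$ determines the conditioning. Thus \eqref{KL} yields $\int_b^{b+\e}g$ for every interval on which the fibres are labelled by time. This proves the claim when $i>k$. When $i\le k$, it shows that the terms with $b\ge\beta$ contribute $G(\beta)$. By the chain rule, the other terms contribute at least
\[
H\big([t]_{(\beta+b_i)/2}\,\big|\,\cB^i(\beta/2,\beta)\big)\ge\tfrac12(\beta-b_i)-E,
\]
where we used \eqref{count} and \eqref{atom}. For $i>l$ we put $T_i=0$, and \eqref{time} still holds.

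\emph{Step 3: adding the directions.} For $2\le i\le l$, let $\xi_i$ be the centre of $[\xi]_{-b_i/2-\e}$, and let $c_i(a)=\min\{2a,a+b_i/2+\e\}$. Put $\xi_{l+1}=\xi$ and $c_{l+1}(a)=2a$. Writing $\pi_i=\pi_{\xi_i}$, define
\begin{gather*}
\cC_i(a)=\big(\xi_i,\ [t]_{c_i(a)},\ [\pi_ip]_{a+\e},\ [\pi_ip\bmod V_{\min\{i,i(a)\}}]_a\big),\\
S_i=\sum_aH\big([\pi_ip]_a\,|\,\cC_i(a)\big).
\end{gather*}
With $S_1=0$, $T_{l+1}=0$ and $\xi_1$ constant, we claim that
\begin{equation}\label{rec}
S_i\ge S_{i-1}+T_i-I(p;\xi_i\,|\,\xi_{i-1}),\qquad2\le i\le l+1 .
\end{equation}

Let $Y=[\pi_ip\bmod V_{\min\{i-1,i(a)\}}]_a$. The terms of $S_i$ split as
\[
H(Y\,|\,\cC_i(a))+H([\pi_ip]_a\,|\,\cC_i(a),Y).
\]
Suppose that $i(a)\ge i$ and fix the value of $\cB^i(a,b+\e)$, where $b=a+b_i/2$. By \eqref{comp} there are $O(1)$ possibilities for $\xi_i$, and by \eqref{proj},
\[
\pi_ip=\text{constant}+2tR^{-b_i/2}e_i+O(R^a).
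\]
Thus $\cC_i(a)$ is determined up to $O(1)$ choices, and $Y$ determines $[t]_b$ up to $O(K)$ choices. It follows that $\sum_aH(Y\,|\,\cC_i(a))\ge T_i$.

For the second part, with $i\ge3$, add $\xi_i$ to the conditioning in $S_{i-1}$. The variables $\cA(a)=(\xi_{i-1},[t]_{c_{i-1}(a)},[\pi_{i-1}p]_a)$ are nested, and $\cC_{i-1}(a)$ lies between $\cA(a+\e)$ and $\cA(a)$. So the loss is at most
\[
\sum_aI\big(\cA(a);\xi_i\,|\,\cA(a+\e)\big)\le I(p;\xi_i\,|\,\xi_{i-1}).
\]
The conditioning confines $p$ to a set of diameter $O(R^{a+b_{i-1}/2+\e})$, on which $\pi_ip-\pi_{i-1}p$ is constant up to $O(R^a)$, by \eqref{proj}. We may therefore replace $\pi_{i-1}$ by $\pi_i$. Replacing $[t]_{c_{i-1}(a)}$ by the coarser $[t]_{c_i(a)}$ can only increase the entropy, and this proves \eqref{rec}.

Summing \eqref{rec} gives $S_{l+1}+I(p;\xi)\ge\sum T_i$. By the chain rule, $H(p)$ is the sum of $I(p;\xi)$, $S_{l+1}$ and the left-hand sides of \eqref{count} and \eqref{normal}. As $H(p)\le\log_R\#X$, the lemma follows from \eqref{time}.
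\end{proof}

\section{Proof of Theorem~\ref{upper}}

We first complete the proof of Proposition~\ref{local}, again omitting errors $O(\e)$. Let $\beta\in J^{-1}\Z$ minimise the piecewise linear function $G(b)-\gamma(1-b)$ on $[\bar b_{k+1},1]$, and let $W\le0$ be the minimum. Then
\begin{equation}\label{argmin}
G(b)-G(\beta)\ge\gamma(\beta-b),\qquad\bar b_{k+1}\le b\le1 .
\end{equation}
For $b<\bar b_{k+1}$, \eqref{rates} and the convexity of $x\mapsto\frac2{x+1}$ give
\[
g-\omega\le1-\Big(\frac2{k+1}+\theta\,\#\{2\le i\le k:\bar b_i>b\}\Big)d' .
\]
For $b\ge\bar b_{k+1}$, \eqref{rates} gives
\[
g-\omega\le1-\frac2{k+1}d'+\frac{\#\{i>k:\bar b_i\le b\}}{k+1}(1-g).
\]
We integrate, using $d(\bar b_i)\ge b_i/2$, \eqref{argmin} and the identities $\frac2{k+1}=\theta k$ and $\frac1{(k+1)^2}=\frac{\theta\gamma}2$. This yields
\begin{equation}\label{first}
\int_0^\beta(g-\omega)\le\gamma\beta-\theta kE-\frac\theta2\sum_{i=2}^kb_i+\frac{\theta\gamma}2\sum_{i>k}(\beta-\bar b_i)_+ .
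\end{equation}
As $G$ is nonincreasing and $\gamma\ge1/2$, \eqref{argmin} also shows that
\[
m_{k+1}\ge\frac\gamma2(\beta-\bar b_{k+1})+G(\beta),\qquad m_{k+2}\ge\frac\gamma2(\beta-\bar b_{k+2})_++\frac{1-\beta}2+W,
\]
the second term being present only when $k=n-1$. Now subtract $\theta$ times the inequality of Lemma~\ref{ent} from \eqref{rates}, and use \eqref{first}. The terms with $E$, $b_i$ and $\bar b_i$ cancel, and $\int_\beta^1\omega$ has a negative coefficient. We are left with
\begin{align*}
\log_R\frac{\|\cN\|^2}{(\#X)^\theta}&\le\gamma_0\beta+\Big(1-\frac2k\Big)G(\beta)-(n-k)\theta\Big(\frac{1-\beta}2+W\Big)\\
&=\gamma_0+\Big(1-\frac2k-(n-k)\theta\Big)W\le\gamma_0,
\end{align*}
since $k\ge3$ and $n-k\le1$. This proves the proposition.

Now let $f$ be spectrally localised where $\sqrt{-\Delta}\simeq N$, and define $R$ by $R^{1+\e}=N$. By the parametrix of Burq, G\'erard and Tzvetkov \cite[Corollary 2.4 and Lemma 2.7]{BGT}, in local coordinates and for small $|t|$,
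\[
e^{i\frac tN\Delta}f(x)=N^{n/2}\int e^{iN\varphi(x,t,\xi)}a_N(x,t,\xi)\tilde f(\xi)\,d\xi,\qquad\|\tilde f\|_2\lesssim\|f\|_2,
\]
up to a negligible error. Here $a_N$ is bounded in $C_c^\infty$, $\partial_t\varphi+|\nabla_x\varphi|_g^2=0$ and $\varphi(x,0,\xi)=x\cdot\xi$. Cover $M$ by $N^{O(\e)}$ balls of radius $cR/N$. In each of them, choose linear coordinates that are orthonormal at the centre, and dilate by $N$. The phase then satisfies the hypothesis of Proposition~\ref{local}, and the amplitude is removed by expanding it in a Fourier series in $\xi$.

Fix a ball and a translate of the lattice $N^{-1}\Z^n$, and choose a time $t(x)\in(0,1)$ for each of the $O(R^n)$ lattice points in the ball. Sort the points according to the interval of length $cR/N^2$ that contains $t(x)$, and then into groups of at most $R^{n-1}$. There are $N^{1+O(\e)}$ groups. After a translation in time, which preserves the $L^2$ norm, the proposition applies to each of them. With $k=n-1$ we have $\gamma_0+\theta(n-1)=\frac{n-2}{n-1}$. Summing, and averaging over the translates of the lattice,
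\[
\Big\|\sup_{0<t<1}|e^{it\Delta}f|\Big\|_{L^2(M)}^2\lesssim N^{1+\frac{n-2}{n-1}+O(\e)}\|f\|_2^2=N^{2s_n+O(\e)}\|f\|_2^2 .
\]
The theorem follows by summing over dyadic $N$. When $n=3$, the choice $k=3$ gives the exponent $19/24$ mentioned in the introduction.\hfill$\Box$

\section{The lens lemma}

We turn to the counterexample, and start afresh with the notation. We use the semiclassical Weyl calculus and Egorov's theorem; see \cite{Zw}. Fix a large integer $m$. Implicit constants may depend on $m$, but the exponents denoted by $C$ are absolute. With $N$ very large in terms of $m$, let
\[
T\simeq N^{1/m},\qquad w=T^{-1/m},\qquad B=\lfloor w^{-1/100}\rfloor,\qquad\kappa=N^{1/2}/T .
\]
We consider frequencies $|\lambda-N|\le\kappa$, and put $h=T^3/\lambda$ and $h_0=T^3/N$.

Write $(r,y)\in\T\times\T^2$, with $\T=\R/\Z$, and consider metrics $dr^2+G(r,y)^{-1}dy\cdot dy$. After multiplying functions by the square root of the volume density, $-\Delta$ becomes $P=D_r^2+D_y\cdot GD_y$ plus a bounded potential. The background metric is given by
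\[
G_0(r)=\begin{pmatrix}\alpha(r)&\beta(r)\\\beta(r)&1\end{pmatrix}.
\]
Here $\alpha$ is smooth and even with $\frac12\le\alpha\le1$, and $\beta$ is smooth and odd with $0\le\beta\le\frac12$ on $[0,\frac12]$. We take $(\alpha,\beta)=(\frac12,0)$ near $r=0$ and $r=\frac12$, and $(\alpha,\beta)=(1,\frac12)$ near $r=\frac14$. Working on the universal cover, set
\[
\eta_0=\big(\sqrt{1-T^{-2}},0\big),\quad b_0=\sqrt{1-G_0\eta_0\cdot\eta_0},\quad\Gamma(r)=\int_0^r\frac{G_0\eta_0}{b_0},\quad\sigma=\eta_0\cdot y+\int_0^rb_0 .
\]
Then $y=\Gamma(r)$ is a geodesic. By symmetry $\Gamma(1)=(\Gamma_1,0)$ with $\Gamma_1\simeq T$, and we adjust $T$ so that $\Gamma_1$ is an integer. We have $b_0\ge1/T$, with equality near $r=\pm\frac14$. There the geodesic is almost reflected, which makes it very sensitive to its direction. This is measured by
\[
\Sigma(r)=T^{-3}\int_0^r\Big(\frac{G_0}{b_0}+\frac{G_0\eta_0\otimes G_0\eta_0}{b_0^3}\Big).
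\]
The matrix $\Sigma(1)$ is diagonal with entries $\simeq1$, and $\Sigma_{12}(r)\simeq1$ for $r$ near $\frac12$.

Fix $\chi\in C_c^\infty(r_0,2r_0)$ with $\int\chi=2\sqrt2$, where $r_0>0$ is small. To insert the \emph{lens} $\Psi$ is to take the periodic extension of
\[
G=\big(1+T^{-3}\chi(r)\Psi(y-\Gamma(r))\big)G_0 .
\]
In the frame that moves with $\Gamma$, and with $\eta=\eta_0+T^{-3}\zeta$, define
\[
b(r,y,\zeta)=\sqrt{1-G(r,y+\Gamma(r))\eta\cdot\eta},\qquad\fh=T^3(b_0-b)-\zeta\cdot\Gamma' .
\]
If $\Psi$ is a polynomial with bounded coefficients, Taylor's formula gives
\[
\fh=\tfrac12\Sigma'(r)\zeta\cdot\zeta+\tfrac1{2\sqrt2}\chi(r)\Psi(y)+O(1/T),
\]
along with all derivatives in $Z=(y,\zeta)$, on bounded sets. We cut symbols off outside a large ball. Up to $O(1/T)$, the flow of $\fh$ over one period is thus the \emph{ideal} map $FL_\Psi$, where
\[
L_\Psi(y,\zeta)=(y,\zeta-\nabla\Psi(y)),\qquad F(y,\zeta)=(y+\Sigma(1)\zeta,\zeta).
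\]

We say that a bounded family in $L^2(\R^2)$ is \emph{localised} in a set if it is microlocally negligible, with parameter $h$, outside its $w^4$--neighbourhood. To a localised solution of
\begin{equation}\label{oneway}
ih\partial_r\psi=\Op_h(\fh)\psi
\end{equation}
we associate the \emph{wave} $v=e^{i\lambda\sigma}\big(\Op_h(b^{-1/2})\psi\big)(r,y-\Gamma(r))$. On each period,
\begin{equation}\label{helm}
\|v\|_2+\|(P-\lambda^2)v\|_2\lesssim T^C .
\end{equation}
Indeed, \eqref{oneway} says that $\lambda^{-1}D_r$ acts as $\Op(b)$ in the original coordinates. On applying it twice to $v$, the terms of order $\lambda^{-1}$ cancel, because $2b\,\partial_r(b^{-1/2})+b^{-1/2}\partial_rb=0$ and functions of $b$ Poisson commute. What remains is $\Op(b^2)v+O(T^C\lambda^{-2})$.

Let $\cT_Z$ be the Weyl translation by $Z$, and let $\widehat S$ be a metaplectic operator for $S$, both with parameter $h$. Consider the window
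\[
\cW=\big\{|y_1|+|\zeta_1|\lesssim w,\quad|y_2|+|\zeta_2|\lesssim w^2\big\}.
\]
A \emph{gate} is an operator of one of two kinds:
\begin{enumerate}
\item[(a)] $\widehat S$, where $S=S_1\oplus S_2$ is bounded and $S_i\in SL_2(\R)$ acts on $(y_i,\zeta_i)$;
\item[(b)] a \emph{mask} $e^{i\varphi(y_i)/h}$, where $\varphi$ is real and affine, with bounded coefficients, on each of $O(B)$ intervals that are separated by at least $w^3$.
\end{enumerate}
Neither $S$ nor $\varphi$ may depend on $\lambda$. A \emph{circuit} $\cC$ is a product of $O(\log N)$ gates. An input is \emph{admissible} if it and its successive images are localised in $\cW$, and over the intervals whenever a mask is applied.

\begin{lemma}\label{lens}
Let $\cC$ be a circuit, and let $L$ be $L_0$ times the number of its gates, where $L_0$ depends only on $m$. There are a point $Z_*$ and a lens $\Psi$, supported in a rectangle with sides $O(w)$ and $B^2w^2$ and satisfying $\|\Psi\|_{C^l}\lesssim w^{-3l}$, with the following property. For each admissible $\psi$ there is a function $v$ on $[0,L]\times\R^2$ that satisfies \eqref{helm} and is negligible unless $|y-\Gamma(r)|\lesssim w$. Near $r=0$ and $r=L$, it is the wave of the solution of \eqref{oneway} that takes there the value $\cT_{Z_*}\psi$ and $\pm\cT_{Z_*}\cC\psi$, respectively.
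\end{lemma}

\begin{proof}
We first allow a different lens in each period. Let $S$ be as in (a), and let $Z,Z'\in\R^4$, $a\in\R$ and $c_1,\dots,c_{L_0}\in\R^2$ be bounded, where $c_1$ and $c_{L_0}$ are the positions of $Z$ and $F^{-1}Z'$. We claim that there are polynomials $\Psi_1,\dots,\Psi_{L_0}$ of degree at most $A=3m^2$, with bounded coefficients, for which the propagator $U$ of \eqref{oneway} satisfies
\begin{equation}\label{block}
U\cT_Z\psi=\pm e^{ia/h}\cT_{Z'}\widehat S\psi+O(h)
\end{equation}
for $\psi$ localised in $\cW$. Moreover, the sign depends only on $S$, and the solution crosses the $l$th lens in a rectangle with centre $c_l$ and sides $O(w)$ and $O(w^2)$.

Consider the ideal maps in one plane $(y_i,\zeta_i)$. There is a quadratic lens $L_*$ for which $FL_*$ has trace zero, so that $(FL_*)^4=1$. Altering the first or last lens of this word produces $L_q$ or $FL_qF^{-1}$, for any quadratic $q$. These two unipotent groups generate any compact subset of $SL_2(\R)$ in boundedly many bounded steps. We can therefore choose lenses $q_l(y_1)+q_l'(y_2)$ such that the product is $S$, and such that the position at one of the lenses is $(y_1+i\zeta_1,y_2+j\zeta_2)$, for each $0\le i,j\le A$. We add linear terms to steer the trajectory from $Z$ through the points $c_l$ to $Z'$. Then we add a constant, so that its action $\int\frac12(\zeta\cdot\dot y-y\cdot\dot\zeta)-\fh$ equals $a$.

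Now consider the map that sends the coefficients of the $\Psi_l$ to the action and the $(A-1)$--jet at $Z$ of the resulting symplectic map. To first order, a variation of the coefficients composes this with the flow of $\sum_l\delta\Psi_l(y_l)$, where $y_l$ is the position at the $l$th lens as a function of the initial point. The constant term of this sum varies the action. By our choice of positions, these sums give all polynomials of degree at most $A$ on $\R^4$, so the map is a submersion. It is uniformly so, as the parameters lie in a compact set. By the implicit function theorem, we can change the coefficients by $O(1/T)$ so that the true flow of $\fh$ has action $a$, and sends $Z+X$ to $Z'+SX+O(|X|^A)$. Its trajectories are within $O(1/T)$ of the ideal ones, which gives the assertion about the rectangles.

To obtain \eqref{block}, conjugate by the translation along the trajectory and by the propagator of the quadratic part of $\fh$. This produces the main term, with the sign of the ideal word. It leaves a Hamiltonian $\fh=O(|X|^3)$ whose flow at the final time is $X+O(|X|^A)$, and we must show that $U\psi=\psi+O(h)$. For $0\le s\le1$, let $\fh_s$ be $s^{-2}\fh(r,sX)$ times a fixed cutoff, with propagator $U_s$. Let $\mathfrak g$ be the Hamiltonian, vanishing at the origin, that generates the variation of its flow in $s$. Then $\partial_s\fh_s-\partial_r\mathfrak g$ is the Poisson bracket of the two. In the Weyl calculus, therefore, $ih\partial_r-\Op_h(\fh_s)$ and $ih\partial_s-\Op_h(\mathfrak g)$ commute up to $O(h^3)$. By Duhamel's formula,
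\[
\big(ih\partial_s-\Op_h(\mathfrak g)\big)U_s=O(h^2).
\]
At the final time $\mathfrak g=O(|X|^{A+1})$, which is $O(h^2)$ where $U_s\psi$ is localised. Thus $\partial_sU_s\psi=O(h)$, and \eqref{block} follows since $U_0=1$.

It remains to fit everything into a single lens. We use disjoint rectangles with sides $O(w)$ and $O(w^2)$, stacked along the $y_2$--axis. For the $g$th gate, choose $Z_g$ so that the positions of $Z_g$ and $F^{-1}Z_g$ are the centres of two of them. The index is cyclic, and $Z_*=Z_1$. A gate of kind (a) is realised by \eqref{block} with $Z=Z_g$ and $Z'=Z_{g+1}$, using new rectangles for the intermediate lenses.

We write a mask as $\widehat F^{-1}\cdot\widehat Fe^{i\varphi/h}$. For the second factor, split the state by smooth cutoffs according to the intervals. On each interval $e^{i\varphi/h}$ is a translation times a phase $e^{ia/h}$, so we can apply \eqref{block} with $S=F$ to each piece, giving it its own intermediate rectangles. The pieces share the first and last rectangles. However, in both they lie over translates of their own intervals, up to $O(1/T)$, and so they remain $\simeq w^3$ apart. They all acquire the same sign. (We insert identity gates and double $L_0$, so that every gate takes the same number of periods.)

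There are $O(B\log N)$ rectangles in all. Let $\Psi$ be the sum of the polynomials, each cut off at scale $w^3$ to the region where it is crossed. Each piece meets only its own polynomials, so its wave satisfies \eqref{helm} for the metric with lens $\Psi$. We start each gate from the exact intermediate state of the circuit. This differs by $O(Bh)$ from the output of the previous gate, and we join the two waves by a cutoff in $r$ just before the junction. The error is $O(\lambda Bh)=O(T^C)$.
\end{proof}

We note three consequences of the proof. The lens can be altered outside its rectangle. The output $\cC\psi$ can be changed by a localised $O(h)$. Finally, $\lambda$ enters $e^{-i\lambda\sigma}v$ only through $1/h=\lambda/T^3$, and differentiating a gate or a propagator in $1/h$ costs $O(1)$ on localised states. So if the input and output have the form $e^{ia/h}\cT_Z\psi_0$, with $a$ bounded and $\psi_0$ independent of $\lambda$, or are images of such states under a circuit, then for all $l$,
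\begin{equation}\label{slow}
\big\|\partial_\lambda^l(e^{-i\lambda\sigma}v)\big\|_{H^2}\lesssim N^CT^{-2l}.
\end{equation}

\section{Proof of Theorem~\ref{lower}}

Our circuit has two parts. A counter acts in $y_1$, and a compressor acts in $y_2$.

\emph{The counter.} Let $\nu$ be the largest integer with $B^\nu h_0^{1/2}\le w/B^3$, so that $\nu\lesssim1$. Choose distinct primes $p_1,\dots,p_{2\nu}\in[B/8,B/4]$. Writing $(y_1,\zeta_1)=\frac wB(Y,Y')$, consider the Gaussian $g=h_0^{-1/4}e^{-y_1^2/2h_0}$ translated to
\[
Y=\sum_{i=1}^\nu d_iB^{-i},\qquad Y'=\sum_{i=1}^\nu d_{\nu+i}B^{-i},\qquad d_i\in\{0,\dots,p_i-1\}.
\]
Given a permutation $\pi$ of the digits, let $\cB_\pi$ consist of three operations:
\begin{itemize}
\item add $\pi(d)$ to $Y'$ where $BY\in d+[-\frac14,\frac12]$;
\item subtract $d/B$ from $Y$ where $Y'\in\pi(d)+[-\frac14,\frac12]$;
\item replace $(Y,Y')$ by $(BY,Y'/B)$.
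\end{itemize}
The first is a mask that is linear on each interval, the second is such a mask conjugated by a rotation, and the third is a product of $O(\log B)$ gates. Together they move the leading digit $d$ of $Y$ to the front of $Y'$, changing it to $\pi(d)$. We apply $\nu$ such steps, with $\pi(d_i)=d_i+1\bmod p_i$, followed by $\cB_{\rm id}^{-\nu}$. This advances each digit of $Y$ by one. Using inverse steps, we then do the same for $Y'$. The width of the Gaussian never exceeds $O(w/B^3)$, so it is admissible, and the linear maps multiply to the identity.

Thus the counter sends $\cT_{Z_j}g$ to $\pm e^{i\alpha_j/h}\cT_{Z_{j+1}}g$, up to a negligible error, where $Z_j$ now denotes the point with digits $d_i=j\bmod p_i$. There are $\prod p_i\simeq B^{2\nu}$ of these points, and they are $B^2h_0^{1/2}$--separated. Each mask contributes to $\alpha_j$ half the symplectic product of its translation and the current centre. So $\alpha_j$ is a sum of $O(1)$ terms of size $O(w^2)$, each of which depends on at most two digits and therefore has period at most $B^2$. If $\bar\alpha$ is the mean, it follows that
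\begin{equation}\label{mean}
\sum_{i<j}(\alpha_i-\bar\alpha)=O(1),
\end{equation}
wherever the sum starts.

\emph{The compressor.} Let $\varrho\in C_c^\infty(-\frac1{10},\frac1{10})$ be even, nonnegative and nonzero, and put
\[
\phi_0(Y)=\sum_{j\in\Z}\widehat\varrho(j)\varrho(Y-j),\qquad\phi_1(Y)=\sum_{j\in\Z}(-1)^j\widehat\varrho(j)\varrho(Y-j).
\]
These are Schwartz functions. By Poisson summation, their Fourier transforms (with kernel $e^{-2\pi iY\xi}$) are supported within $\frac1{10}$ of $\Z$ and of $\Z+\frac12$, respectively. Let $\mathsf Z$ multiply by $(-1)^j$ near $Y=j$, and let $\mathsf X$ multiply the Fourier transform by $(-1)^j$ near $j/2$. Then $\mathsf Z$ interchanges $\phi_0$ and $\phi_1$, while $\mathsf X\phi_i=(-1)^i\phi_i$. On the span of $\phi_0$ and $\phi_1$, the commutator $\mathsf Y=[\mathsf X,\mathsf Z]$ therefore has eigenvalues $\pm2i$. Choose $\phi\ne0$ there with $\mathsf Y\phi=2i\phi$.

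The word $\mathsf G(z)=e^{iz\mathsf Z}e^{iz\mathsf X}e^{-iz\mathsf Z}e^{-iz\mathsf X}$ equals $\exp(z^2\mathsf Y+O(z^3))$. If $\mathsf G(z)=\exp(cz^2\mathsf Y+O(z^l))$ with $l\ge3$, then, as in Richardson extrapolation,
\[
\mathsf G(z)^{2^l}\mathsf G(2z)^{-1}=\exp\big((2^l-4)cz^2\mathsf Y+O(z^{l+1})\big).
\]
Iterating, we find $q>0$ and a word $\mathsf G$ in $e^{\pm iz\mathsf X}$ and $e^{\pm iz\mathsf Z}$, depending only on $m$, with
\begin{equation}\label{word}
\mathsf G(z)\phi=e^{iqz^2}\phi+O(z^{6m}).
\end{equation}

Let $\mu\in2\pi N^{-1}\Z$ be small, and let $z=\mu(\lambda-N)$. Then $e^{iT^3\mu/h}=e^{iz}$. Starting from $h_0^{-1/4}\phi(y_2/h_0^{1/2})$, we dilate until the teeth are $w^2/B$ apart. A mask with values $\pm T^3\mu$ on the teeth $|j|\le B$ then acts as $e^{\pm iz\mathsf Z}$, the other teeth being negligible, and we undo the dilation. Conjugating by a rotation gives $e^{\pm iz\mathsf X}$. In that case the spacing of the teeth depends on $\lambda$, but only through a factor $1+O(N^{-1/2})$, so the same intervals serve for all $\lambda$. Thus $\mathsf G(z)$ is a circuit, whose length does not depend on $\mu$.

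\emph{A packet that does not disperse.} Let $\cC$ consist of an identity gate, the counter, the compressor and a constant mask $e^{ic_0/h}$, and apply Lemma~\ref{lens}. We call $jL\le r\le(j+1)L$ the $j$th lap. In the moving frame, $\sigma$ increases over each lap by
\[
\ell=L\int_0^1b_0^{-1}\simeq LT .
\]
Choose $\mu\in2\pi N^{-1}\Z$ nearest to $(\ell/2Nq)^{1/2}$, and put $\tau=q\mu^2$. Then $2N\tau-\ell=O(\mu)$ and $|z|\le T^{-1/3}$, so the error in \eqref{word} is $O(N^{-2})$. We remove it from the output, which does not affect \eqref{slow}. Take $c_0=T^3(2N\tau-\ell)-\bar\alpha$. Apart from a sign, the phase acquired on the $j$th lap is then
\[
\lambda\ell+qz^2+\frac{\alpha_j+c_0}h=\tau\lambda^2+\tau N^2+\frac{\alpha_j-\bar\alpha}h .
\]
The term $\tau\lambda^2$ is exactly what the Schr\"odinger flow removes in time $\tau$.

Joining the laps, we obtain $v_\lambda$ on $\R^3$. On the $j$th lap it is $e^{ij\tau\lambda^2}$, times a unimodular constant, times the translate of a function satisfying \eqref{helm} and \eqref{slow}; here we used \eqref{mean}. With a nonnegative bump function $a$ supported in $(-1,1)$, set
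\[
u(t)=\kappa^{-1/2}\int e^{-it\lambda^2}v_\lambda\,a\Big(\frac{\lambda-N}\kappa\Big)\,d\lambda .
\]
Integrating by parts with \eqref{slow}, we see that on the $j$th lap both $u$ and $(i\partial_t-P)u$ are negligible, and rapidly decaying, outside the region
\[
|\sigma-j\ell-2N(t-j\tau)|\le1/T .
\]
At each time they therefore live on a set of diameter $O(w)$ in the moving frame. Such a set projects injectively to $\T^3$, and we identify $u$ with its periodisation.

A time interval of length $T^{-C_1}$ involves $O(NT^{-C_1})$ laps. By \eqref{helm} and Plancherel's theorem in $t$, the squared $L^2_{t,r,y}$ norm of $(i\partial_t+\Delta)u$ on each lap is $O(T^C/N)$. Taking $C_1$ large, the Cauchy--Schwarz inequality and Duhamel's formula give
\begin{equation}\label{duh}
\|u(t_0+t)-e^{it\Delta}u(t_0)\|_{L^2(\T^3)}\lesssim1/T,\qquad0\le t\le T^{-C_1}.
\end{equation}

Let $I$ be a small fixed interval around $\frac12$. When $r$ is near $jL+I$, the state has passed a single polynomial lens. By the conjugation in the proof of Lemma~\ref{lens} and Duhamel's formula, it equals
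\[
e^{i\vartheta(r,y)/h}\,h_0^{-1/2}\,\Phi_{j,r}\Big(\frac{y-y_j(r)}{h_0^{1/2}}\Big)+O_{L^2}(h_0^{1/2}).
\]
Here $\vartheta$ is bounded in $C^1$, $\Phi_{j,r}$ lies in a compact set of nonzero Schwartz functions, and neither depends on $\lambda$. The centre $y_j(r)$ is a bi-Lipschitz function of $Z_j$. Indeed, the lens replaces $\zeta_1$ by $\zeta_1'=\zeta_1+cy_1$, and the position is then
\[
\big(y_1+\Sigma_{11}(r)\zeta_1',\ \Sigma_{12}(r)\zeta_1'\big)+\text{constant},
\]
up to $O(1/T)$ in $C^1$.

We now integrate in $\lambda$, noting that $|t-j\tau|\kappa^2\lesssim1/T$ and $\kappa h_0\le T^{-2}$. While the packet crosses $I$, we get $u(t)=U(t)+O_{L^2}(1/T)$, where $U$ comes from the main term and satisfies $\|U(t)\|_{H^s}\lesssim N^s$ for $0\le s\le1$. Moreover, there are sets $E_j\subset I\times\T^2$, whose slices are discs of radius $ch_0^{1/2}$, such that at each point of $E_j$,
\begin{equation}\label{big}
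|U(t)|\gtrsim(\kappa/h_0)^{1/2}=N^{3/4}T^{-2}\quad\text{on a time interval of length}\simeq\frac1{N\kappa}.
\end{equation}
The sets for distinct $Z_j$ are disjoint, so their union $E$ has measure $\simeq B^{2\nu}h_0\gtrsim w^2B^{-8}$.

\emph{The flat factor.} Let $d=n-3$ and $D=\lfloor N^{\frac1{2(n-1)}}\rfloor$, and let $\Lambda\simeq N/D$ be a multiple of $2D^d$. Put $\omega=(D^{-1},\dots,D^{-d})$ and, on the standard torus $\T^d$,
\[
f_*(x)=D^{-d/2}\sum_{l\in\{1,\dots,D\}^d}e^{2\pi i\Lambda(l+\omega/2)\cdot x}.
\]
(If $d=0$, take $f_*=1$.) At the times $t_i=i/(2\pi\Lambda^2)$ the quadratic phases disappear, so $|e^{it_i\Delta}f_*|\gtrsim D^{d/2}$ on
\[
\big\{x:\dist(\Lambda x-i\omega,\Z^d)\le c_d/D\big\}.
\]
These sets have measure $\simeq D^{-d}$. They are disjoint for $D^d$ consecutive values of $i$, because if $0<i<D^d$, then some coordinate of $i\omega$ is a nonzero multiple of $1/D$ modulo one.

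Divide a full cycle of the counter into at most $T^C$ overlapping time intervals of length $T^{-C_1}$, each starting at a time $t_0$ when the packet is over $I$. For each, take the datum $U(t_0)\otimes f_*$ on the product $\T^3\times\T^d$. The interval in \eqref{big} contains $\simeq\Lambda^2/(N\kappa)\gtrsim TD^d$ of the times $t_0+t_i$, and a whole crossing of $I$ contains $O(\Lambda^2/N)$. At each of these times, by \eqref{duh} and Chebyshev's inequality, the lower bound \eqref{big} passes to the true solution outside a set of measure $O(T^{-2}h_0/\kappa)$. Hence all but a proportion $O(T^{-2})$ of the points of $E$ have a run of $D^d$ consecutive times, for at least half of which it does pass. For such a point, and for a proportion $c>0$ of $\T^d$ that depends only on $d$, one of our solutions exceeds
\begin{equation}\label{height}
N^{\frac34+\frac{n-3}{4(n-1)}}T^{-3}=N^{s_n}T^{-3}
\end{equation}
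in modulus at one of the times $t_i\in(0,T^{-C_1}]$.

\emph{Conclusion.} The set $E$ is small, but the rectangle that supports the lens is much smaller, with area $O(B^2w^3)$. As $G_0$ is independent of $y$, we can use many translates of the construction. We choose them one at a time. Suppose that the translates of $E$ so far cover less than a quarter of $I\times\T^2$. Then, with probability at least $1/2$, a random translate adds measure at least $|E|/2$. So $O(B^8w^{-2})$ steps suffice, and the rectangles have total area $O(B^{10}w)=o(1)$. We can therefore also require at each step that the new rectangle miss the previous ones, as well as any closed set of area at most $1/10$ that was fixed before choosing $N$.

We carry this out for each large $m$ in turn, with $N=N_m$ increasing rapidly, always avoiding the earlier lenses. (Across a lens, the moving frames of different stages differ by $O(T^{-2})$, with $T$ from the earlier stage, which does not affect the areas.) The $m$th perturbation of $G_0$ is $O(1/T)$ in $C^l$ for $l\le m/2$. Thus the perturbations sum to a smooth metric, and the estimates of every stage hold for it. At stage $m$ we have at most $T_m^C$ data $f_{m,i}$, with $\|f_{m,i}\|_{H^s}\le T_mN_m^s$. We also have a set $\Omega_m$, with measure bounded below independently of $m$, at each point of which one of the solutions exceeds \eqref{height} at one of finitely many times in $(0,T_m^{-C_1}]$. Let $t_j\to0$ list all of these times.

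With independent random signs, put
\[
f=\sum_mm\,N_m^{-s_n}T_m^3\sum_i\pm f_{m,i}.
\]
Since $T_m\simeq N_m^{1/m}$, the series converges absolutely in $H^s$ for all $s<s_n$. For almost every $x\in\Omega_m$, changing one sign shows that $|e^{it_j\Delta}f(x)|\ge m$ at the relevant time with probability at least $1/2$. So, for almost every $x\in\limsup\Omega_m$, we have $\limsup_j|e^{it_j\Delta}f(x)|=\infty$ with probability at least $1/2$. This set has positive measure, and Fubini's theorem provides the required choice of signs.\hfill$\Box$

\end{document}
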